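\documentclass[11pt]{amsart}
\usepackage{amsmath,amsthm,amssymb}
\usepackage[margin=2.6cm]{geometry}
\usepackage{hyperref}

\newtheorem{theorem}{Theorem}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{definition}
\newtheorem{remark}[theorem]{Remark}

\newcommand{\C}{\mathbb{C}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\N}{\mathbb{N}}
\newcommand{\ii}{\mathrm{i}}
\newcommand{\fa}{\mathfrak{a}}
\newcommand{\ft}{\mathfrak{t}}
\newcommand{\cE}{\mathcal{E}}
\newcommand{\cR}{\mathcal{R}}
\newcommand{\cT}{\mathcal{T}}
\newcommand{\cU}{\mathcal{U}}
\newcommand{\cW}{\mathcal{W}}
\newcommand{\cZ}{\mathcal{Z}}
\newcommand{\Wi}{\mathcal{W}^{\mathrm{inst}}}
\DeclareMathOperator{\sgn}{sgn}
\DeclareMathOperator{\Hom}{Hom}

\title{Periodic Toda spectra and the universal centralizer}
\author{Claude}
\date{Autonomous unpublished manuscript}

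\begin{document}

\begin{abstract}
A complex simple Lie algebra and a dominant root determine a periodic quantum Toda lattice. The Nekrasov--Shatashvili conjecture describes its spectrum by Bethe equations, whose potential is a limit of an instanton partition function. Exact quantization conditions of this kind have been established in type $A$. We prove them in every Lie type.

Our main result continues the Bethe equations to an entire map with values in a multiplicative universal centralizer. For every positive coupling, the joint spectrum is simple and equals the preimage of the identity section. We also prove that the Nekrasov--Shatashvili series converges at weak coupling, and that the Bethe ansatz there produces a complete orthogonal basis of eigenfunctions.
\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

\subsection{Motivation and context}
Kostant \cite{Kostant} solved the non-periodic Toda lattice uniformly in all Lie types, by embedding its level sets into centralizers of regular elements. Crooks \cite{Crooks} assembled these embeddings over a dense open subset of phase space, obtaining a map to the universal centralizer that turns the Toda flows into translations. The quantized system also has a uniform solution, given by Whittaker functions.

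The periodic quantum lattice is harder. Its potential is confining, so its spectrum is discrete, and the basic problem is to determine this spectrum. Complete integrability is known in all types by work of Goodman--Wallach \cite{GW1}, Etingof \cite{Etingof} and Mare \cite{Mare}. Goodman and Wallach \cite{GW3} also studied the joint eigenfunctions and their monodromy. In type $A$, exact quantization conditions come from separation of variables and Baxter's equation, through the work of Gutzwiller \cite{Gutzwiller}, Sklyanin \cite{Sklyanin}, Pasquier--Gaudin \cite{PG}, Kharchev--Lebedev \cite{KhL} and An \cite{An}.

Nekrasov and Shatashvili \cite{NS} proposed an answer that makes sense for every simple group. They extract a function $\cW(a)$ from the partition function of pure $\mathcal{N}=2$ gauge theory, and predict that the spectrum is given by the Bethe equations $\exp(\partial\cW/\partial a)=1$. For type $A$, see Kozlowski--Teschner \cite{KT} and Meneghelli--Yang \cite{MY}. To our knowledge there has been no proof in other types. Part of the problem is to give the equations a meaning. The function $\cW$ is defined by a formal series with infinitely many poles, and the equations have spurious solutions such as $a=0$.

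We prove the prediction in all types. Both difficulties disappear once the equations are regarded as taking values in a universal centralizer.

\subsection{Outline of results}\label{Subsection: Outline}
Let $\mathfrak{g}$ be a complex simple Lie algebra of rank $r$. Write $\cR$ for its root system, $W$ for its Weyl group, $\fa$ for the real span of $\cR$, and $\ft:=\fa\otimes\C$. We fix the following data:
\begin{itemize}
\item[(i)] simple roots $\alpha_1,\ldots,\alpha_r$, with positive roots $\cR_+$;
\item[(ii)] a dominant root $\theta$, i.e.\ the highest root or the highest short root, and $\alpha_0:=-\theta$;
\item[(iii)] the invariant form $\langle\cdot,\cdot\rangle$ on $\ft$ with $\langle\theta,\theta\rangle=2$, and the coroots $\alpha^\vee:=2\alpha/|\alpha|^2$.
\end{itemize}
Let $q=e^\tau$ be a coupling constant. The \textit{periodic Toda operator} on $\fa$ is
\begin{equation}\label{Equation: Toda}
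H_1:=\Delta-V,\qquad V:=\sum_{i=0}^r|\alpha_i|^2y_i,\qquad y_0:=qe^{\langle\alpha_0,x\rangle},\quad y_i:=e^{\langle\alpha_i,x\rangle}\ \ (i\geq1).
\end{equation}
Arbitrary positive coefficients and Planck constant reduce to this case, with $q>0$, by translating $x$ and rescaling the operator. It belongs to a commuting family $H_1,\ldots,H_r$. For $q>0$, the \textit{joint spectrum} is the set of $E\in\C^r$ for which the equations $H_k\psi=E_k\psi$ have a common non-zero solution in $L^2(\fa)$.

Let $Z(a,\kappa;y)$ be the power series in $y_0,\ldots,y_r$ with constant term $1$ that satisfies
\begin{equation}\label{Equation: Nonstationary}
\big(H_1+2\kappa\,q\partial_q-\langle a,a\rangle\big)\,e^{\langle a,x\rangle}Z=0.
\end{equation}
Its coefficients are rational in $(a,\kappa)\in\ft\times\C$. Suppose that $\theta$ is short or that $\cR$ is simply laced. Braverman \cite{Braverman} then identifies $Z$, up to normalization, with the instanton partition function for the group with roots $\cR^\vee$, the instantons having a Borel reduction along a line; see also \cite{BE}. In all cases we take the Nekrasov--Shatashvili limit of this series:
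\begin{equation}\label{Equation: Limits}
\Wi(a,q):=\lim_{\kappa\to0}\kappa\log Z,\qquad F(a;y):=\lim_{\kappa\to0}e^{-\Wi/\kappa}Z.
\end{equation}
Both limits exist coefficientwise. They converge for $a$ in a tube $\cT$ about $\ii\fa$, for $|q|$ less than some $q_1>0$, and for small $y$ (Proposition \ref{Proposition: Floquet}). Moreover,
\begin{equation}\label{Equation: chi}
\chi_a:=e^{\langle a,x\rangle}F(a;y)\prod_{\alpha\in\cR_+}\Gamma(1+\langle a,\alpha^\vee\rangle)^{-1}
\end{equation}
extends to an entire joint eigenfunction. Its eigenvalue $E(a,q)\in\C^r$ obeys the Matone relation
\begin{equation}\label{Equation: Matone}
E_1(a,q)=\langle a,a\rangle-2q\partial_q\Wi(a,q).
\end{equation}
The \textit{Nekrasov--Shatashvili function} is
\begin{equation}\label{Equation: W}
\cW(a,\tau):=-\frac{\tau}{2}\langle a,a\rangle+\sum_{\alpha\in\cR_+}c_\alpha\int_0^{\langle a,\alpha^\vee\rangle}\log\frac{\Gamma(1+z)}{\Gamma(1-z)}\,dz+\Wi(a,e^\tau),
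\end{equation}
where $c_\alpha:=\min(1,|\alpha|^2/2)$. Thus $c_\alpha=1$ in the gauge-theoretic cases.

Now let $\Lambda$ be the coweight lattice and $M$ the lattice spanned by $W\theta$. Consider the tori $A:=\Hom(\Lambda,\C^\times)$ and $B:=\Hom(M,\C^\times)$. The \textit{multiplicative universal centralizer} $\cZ\to A/W$ is a commutative group scheme, recalled in Section \ref{Section: Centralizer}. Over the free orbits in $A$, its points are the classes $[t,b]\in(A\times B)/W$, and its identity section is $b=1$.

\begin{theorem}\label{Theorem: Main}
There is a unique holomorphic map $\varphi:\C^r\times\C\to\cZ$ such that
\begin{equation}\label{Equation: Main}
\varphi\big(E(a,e^\tau),\tau\big)=\big[e^{2\pi\ii a},\,e^{\nabla\cW(a,\tau)}\big]
\end{equation}
whenever $a\in\cT$ is regular and $|e^\tau|<q_1$. The following hold for every $\tau\in\R$.
\begin{itemize}
\item[(i)] A point $E\in\C^r$ is in the joint spectrum if and only if $\varphi(E,\tau)$ lies on the identity section.
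\item[(ii)] Every point of the joint spectrum has multiplicity one.
\end{itemize}
\end{theorem}

At weak coupling no analytic continuation is needed, and the Bethe equations account for the whole spectrum as they stand. Write $M^*\subseteq\fa$ for the lattice dual to $M$.

\begin{theorem}\label{Theorem: Bethe}
There is a $q_0>0$ such that the following hold for $0<q<q_0$ and $\tau=\log q\in\R$.
\begin{itemize}
\item[(i)] For each strictly dominant $\xi\in M^*$, the equation $\nabla\cW(a,\tau)=2\pi\ii\,\xi$ has a unique solution $a_\xi\in\ii\fa$.
\item[(ii)] The functions $\sum_{w\in W}\sgn(w)\chi_{wa_\xi}$ form an orthogonal basis of $L^2(\fa)$, with joint eigenvalues $E(a_\xi,q)$.
\end{itemize}
The energies $-E_1(a_\xi,q)$ continue analytically to all $q>0$. For every such $q$, they list the eigenvalues of $-\Delta+V$ with multiplicity.
\end{theorem}

The proof rests on a hidden symmetry. The joint eigenfunctions with a given eigenvalue form a space of dimension $|W|$, and those decaying across a given wall of the potential form a subspace of half that dimension. These $r+1$ subspaces define an action of the affine Weyl group and its Demazure operators. The translations in this group act by $e^{\nabla\cW}$, and bound states are the vectors fixed by all the Demazure operators.

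Several ingredients have precedents. Combining Floquet solutions so as to obtain decay is Gutzwiller's idea \cite{Gutzwiller}. With $\Wi$ omitted, the Bethe equations are the asymptotic conditions of \cite{Sutherland,AFKRY}. Partition functions with a defect are used as eigenfunctions in \cite{AT}, and spectra are viewed as Lagrangian intersections in \cite{NW,NRS}. For Demazure operators and their relation to universal centralizers, see \cite{KK,BFM,GG}. Jin and Yun \cite{JY} connect the classical periodic lattice with multiplicative universal centralizers through mirror symmetry.

Our arguments use no gauge theory, and \eqref{Equation: Limits} serves as the definition of $\Wi$. We do not compare $E_2,\ldots,E_r$ with gauge-theoretic observables, and we do not treat the lattice attached to the non-reduced root system.

\subsection{Organization}
Section \ref{Section: Notation} fixes notation, and Section \ref{Section: Centralizer} describes $\cZ$. Section \ref{Section: Toda} studies eigenfunctions at infinity, where non-periodic Kostant--Toda lattices govern their growth. Section \ref{Section: NS} constructs the Floquet solutions and computes how they reflect at a wall. Theorems \ref{Theorem: Main} and \ref{Theorem: Bethe} are proved in Section \ref{Section: Relationship}.

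\section{Notation and conventions}\label{Section: Notation}
Set $I:=\{0,\ldots,r\}$, $N:=|W|$ and $\N:=\Z_{\geq0}$. For $n\in\C^I$ write $\bar n:=\sum n_i\alpha_i$, and let $e_i$ denote the standard basis vectors of $\C^I$. There are unique positive integers $m=(m_i)_{i\in I}$ with $m_0=1$ and $\bar m=0$. We put $h:=\sum m_i$. A monomial $y^n$ has $\bar n=0$ exactly when it is a power of $y^m$, and we identify $y^m$ with $q$. Note that $\langle\alpha_j,\alpha_i^\vee\rangle\in\Z_{\leq0}$ for $i\neq j$.

The letter $S$ always denotes a non-empty proper subset of $I$. The roots $\alpha_i$, $i\in S$, are a base of a root system with Weyl group $W_S\subseteq W$, and we set $N_S:=N/|W_S|$. Let $v_S\in\fa$ be the vector for which $\langle\alpha_i,v_S\rangle$ equals $1$ on $S$ and is constant on $I\setminus S$. This constant is negative. We abbreviate $v_{\{i\}}$ to $v_i$. Since roots are primitive in the root lattice, we may also choose $\omega_i\in\Lambda$ with $\langle\alpha_i,\omega_i\rangle=1$ for each $i\in I$.

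Let $s_i\in W$ be the reflection in $\alpha_i$. In the affine Weyl group $\widetilde W:=M\rtimes W$, we write $\mathsf b^\mu$ for translation by $\mu\in M$. This group is generated by the reflections $\tilde s_0:=\mathsf b^\theta s_0$ and $\tilde s_i:=s_i$ $(i\geq1)$ in the walls of an alcove. Every reflection in $\widetilde W$ is conjugate to some $\tilde s_i$. The $\tilde s_i$ with $i\in S$ generate a subgroup that projects isomorphically onto $W_S$.

Finally, set
\[
\cT:=\Big\{a\in\ft:\ |\mathrm{Re}\,a|<\tfrac14\min_{\alpha\in\cR}|\alpha|\Big\}.
\]
The short roots are shortest non-zero vectors of the root lattice. Hence
\begin{equation}\label{Equation: Denominators}
\big||\bar n|^2+2\langle a,\bar n\rangle\big|\geq\tfrac12|\bar n|^2\qquad\text{for } a\in\cT,\ n\in\Z^I.
\end{equation}
If $a\in\cT$ is regular, then no $\langle a,\alpha^\vee\rangle$ is an integer, and the $N$ points $e^{2\pi\ii wa}\in A$ are distinct.

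\section{The universal centralizer}\label{Section: Centralizer}
We need $\cZ$ only through its description by equivariant maps, which is given in \ref{Subsection: Cameral}. Section \ref{Subsection: Demazure} records two classical identities.

\subsection{The group scheme}\label{Subsection: Cameral}
Let $R:=\C[A]$, with basis $T^\lambda$, $\lambda\in\Lambda$. The torus $A$ is a maximal torus of the simply-connected group $\widehat G$ with roots $\cR^\vee$. Thus $R$ is free of rank $N$ over $R^W$ \cite{Steinberg}. Given $s\in A/W$, let $R_s$ be the $N$-dimensional algebra of functions on the scheme-theoretic fibre of $A\to A/W$ over $s$.

A point of $\cZ$ over $s$ is a homomorphism $M\to R_s^\times$, $\mu\mapsto b^\mu$, such that
\begin{align}
w(b^\mu)&=b^{w\mu}&&\text{for all }w\in W,\ \mu\in M,\label{Equation: Z1}\\
1-b^\mu&\in(1-T^{\alpha^\vee})R_s&&\text{for all }\alpha\in\cR,\ \mu\in M\cap\R\alpha.\label{Equation: Z2}
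\end{align}
The identity section is given by $b^\mu=1$ for all $\mu$. A family of points is holomorphic if $s$ and the coordinates of the $b^\mu$ in an $R^W$-basis of $R$ are holomorphic. If $s$ is the free orbit of $t\in A$, then evaluation at $t$ identifies the fibre of $\cZ$ with $B$. This explains the notation $[t,b]$.

\begin{remark}
Suppose that $\theta$ is the highest root. Then $M$ is the root lattice of $\widehat G$, and the above is the Donagi--Gaitsgory description \cite{DG} of
\[
\{(g,x)\in\widehat G_{\mathrm{ad}}\times\Sigma:\ gxg^{-1}=x\},
\]
where $\Sigma\subseteq\widehat G$ is a Steinberg section. If $\theta$ is short, then $B$ is the torus dual to $A$, as in the $K$-theoretic construction of \cite{BFM}. We will not use these identifications.
\end{remark}

\subsection{Demazure operators}\label{Subsection: Demazure}
Let $R'$ be obtained from $R$ by inverting all $1-T^{\alpha^\vee}$. In $R'\rtimes W$, set
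\begin{equation}\label{Equation: pi}
\pi_i:=(1-T^{-\alpha_i^\vee})^{-1}(1-T^{-\alpha_i^\vee}s_i),\qquad\pi_S:=\pi_{i_1}\cdots\pi_{i_l},
\end{equation}
where $s_{i_1}\cdots s_{i_l}$ is a reduced word for the longest element of $W_S$. Demazure's formula \cite{Demazure} states that
\begin{equation}\label{Equation: Demazure}
\pi_S=\sum_{w\in W_S}w\cdot\prod_\alpha(1-T^{-\alpha^\vee})^{-1},
\end{equation}
the product being over the positive roots determined by $S$. Write $\pi_\circ$ for $\pi_{\{1,\ldots,r\}}$. The $R^W$-valued pairing $(f,f')\mapsto\pi_\circ(ff')$ on $R$ is perfect \cite[Section 1]{KL}. Dual bases $\zeta_j,\zeta_j'$ of $R$ therefore satisfy
\begin{equation}\label{Equation: Dual bases}
\sum_{j=1}^N\zeta_j\,\pi_\circ\,\zeta_j'=1\quad\text{in }R'\rtimes W.
\end{equation}

\section{The periodic Toda lattice}\label{Section: Toda}
Section \ref{Subsection: Basics} rewrites the eigenvalue problem as a first-order system, whose leading term at infinity is analyzed in \ref{Subsection: Infinity}. This yields the subspaces of decaying solutions in \ref{Subsection: Walls} (Proposition \ref{Proposition: Walls}) and a test for square-integrability in \ref{Subsection: L2} (Proposition \ref{Proposition: L2}).

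\subsection{The basics}\label{Subsection: Basics}
Let $\mathcal D$ be the algebra generated by commuting elements $\partial_v$, linear in $v\in\ft$, and commuting variables $y_i$, subject to $[\partial_v,y_i]=\langle\alpha_i,v\rangle y_i$. Filter it by $\deg\partial_v=1$ and $\deg y_i=2$. Its associated graded algebra is $\C[p,y]$, with $p\in\ft$. Choose real homogeneous generators $f_1=\langle p,p\rangle,f_2,\ldots,f_r$ of $\C[\ft]^W$, of degrees $d_1,\ldots,d_r$.

\begin{theorem}[\cite{GW1,Etingof,Mare}]
There are commuting elements $H_1=\Delta-V,H_2,\ldots,H_r$ of $\mathcal D$ such that $H_k$ has degree $d_k$ and reduces to $f_k(\partial)$ when all $y_i$ are set to zero.
\end{theorem}

If an element of $\mathcal D$ commutes with $H_1$, then its terms $y^nP_n(\partial)$ of least order in $y$ commute with $\Delta$, and so have $\bar n=0$. Since $d_k<2h$ in every type, the $H_k$ are unique. In particular, the formal adjoint of $H_k$ is $(-1)^{d_k}H_k$. For $q>0$ the potential tends to infinity, so $H_1$ has compact resolvent. By Agmon's estimate and elliptic regularity, its eigenfunctions and their derivatives decay faster than any exponential. Hence $L^2(\fa)$ has an orthonormal basis of joint eigenfunctions.

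Given $c\in\C^I$, let $\mathcal D$ act on functions on $\ft$ by $y_i=c_ie^{\langle\alpha_i,x\rangle}$. Denote by $\cE(E,c)$ the space of solutions of $H_k\psi=E_k\psi$, $k=1,\ldots,r$. We write $\cE(E,\tau)$ when $c=(e^\tau,1,\ldots,1)$.

Let $h_k(p,y)$ be the symbol of $H_k$, and let $g_1=1,g_2,\ldots,g_N$ be a homogeneous basis of $\C[\ft]$ over $\C[\ft]^W$. As $h_k(p,0)=f_k(p)$, the $g_j$ are a basis of $\C[p,y]$ over $\C[y,h_1,\ldots,h_r]$. The products $y^ng_j(\partial)H_1^{k_1}\cdots H_r^{k_r}$ are therefore a basis of $\mathcal D$ adapted to its filtration. Expanding $\partial_vg_j(\partial)$ in this basis shows that the eigenvalue problem is equivalent to an integrable system
\[
\partial_v\vec\psi=C(v,y,E)\,\vec\psi,\qquad\vec\psi:=(g_j(\partial)\psi)_{j=1}^N,
\]
with polynomial coefficients (cf.\ \cite{GW3}). Thus $\cE(E,c)$ is an $N$-dimensional space of entire functions, and these spaces form a holomorphic vector bundle $\cE$. The algebra $R$ acts on it by
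\[
(T^\lambda\psi)(x):=\psi(x+2\pi\ii\lambda).
\]

To study growth, we set
\[
\varrho:=\max_j|y_j|^{1/2},\qquad u=u_\psi:=\big(\varrho^{-\deg g_j}g_j(\partial)\psi\big)_{j=1}^N.
\]
Give $E_k$ degree $d_k$. The entry $C_{jl}$ then has degree at most $1+\deg g_j-\deg g_l$. For $\varrho\geq1$ and bounded $v$ and $E$, it follows that almost everywhere along a line in the direction $v$,
\begin{equation}\label{Equation: Rescaled}
\partial_vu=\varrho\big(C^0(v,y/\varrho^2)+O(\varrho^{-1})\big)u.
\end{equation}
Here $C^0(v,y)$ is the transposed matrix of multiplication by $\langle p,v\rangle$ on $\C[p]/(h_1(p,y),\ldots,h_r(p,y))$. One consequence is that, for large $\varrho(x)$ and bounded $x'\in\ft$,
\begin{equation}\label{Equation: Gronwall}
e^{-C|x'|\varrho(x)}|u(x)|\leq|u(x+x')|\leq e^{C|x'|\varrho(x)}|u(x)|.
\end{equation}

\subsection{Kostant--Toda lattices at infinity}\label{Subsection: Infinity}
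Let $Y$ be the compact set of all $\bar y\in[0,1]^I$ with $\max_j\bar y_j=1$ and $\min_j\bar y_j=0$. Fix $\bar y\in Y$ and let $S$ be its support. Call $v\in\fa$ \textit{admissible} if $\langle\alpha_i,v\rangle=1$ for all $i\in S$. The next proof uses the Perron--Frobenius argument of \cite{CL}.

\begin{lemma}\label{Lemma: Perron}
The matrices $C^0(v,\bar y)$, for $v$ admissible, commute and have the same semisimple part. This part has a negative eigenvalue of multiplicity $N_S$, and its other eigenvalues have strictly larger real part. If $\bar y=e_i$, then the eigenvalues are $\pm1$.
\end{lemma}

\begin{proof}
Set $y_j=0$ for $j\notin S$. Then $h_1=\langle p,p\rangle-\sum_{i\in S}|\alpha_i|^2y_i$ is the Hamiltonian of a non-periodic Kostant--Toda lattice. Kostant's integrals give a homomorphism $f\mapsto\overline f$ from $\C[\ft]^{W_S}$ to $\C[p,y_S]$, where $\overline f$ Poisson-commutes with $h_1$ and $\overline f(p,0)=f(p)$. These properties determine $\overline f$, by the least-order argument above and the linear independence of the $\alpha_i$, $i\in S$. Hence $h_k=\overline{f_k}$.

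By Kim's theorem \cite{Kim}, the quotient of $\C[p,y_S]$ by all $\overline f$ with $f(0)=0$ is the quantum cohomology ring of the full flag variety with simple coroots $\alpha_i$, $i\in S$. Now $\C[p,y_S]$ is free over $\C[y_S]\otimes\C[\ft]^{W_S}$, and $\C[\ft]^{W_S}/(f_1,\ldots,f_r)$ is local of dimension $N_S$. So $\C[p]/(h_k(p,\bar y))$ has a filtration with $N_S$ quotients, each isomorphic to the quantum cohomology at $\bar y$.

Two admissible vectors differ by a $W_S$-fixed vector, which acts by zero on these quotients. This gives the first assertion. By the quantum Chevalley formula \cite{FW}, multiplication by $\langle p,v\rangle$ has a non-negative matrix in the Schubert basis. Its entry from $w$ to $ws_i$ is positive for all $w\in W_S$ and $i\in S$, so the matrix is irreducible. It thus has a simple positive eigenvalue that exceeds the real part of every other eigenvalue. It is also conjugate to its negative, since it reverses the parity of length. This proves the second assertion. For $\bar y=e_i$, the points of the quantum cohomology are $p=\pm\alpha_i$.
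\end{proof}

For $0<\varepsilon<1$, let $\cU(\bar y,\varepsilon)$ be the set of $y\in\C^I$ with $\varrho>1/\varepsilon$ and $|y_j/\varrho^2-\bar y_j|<\varepsilon$ for all $j$. On this set $\partial_v\varrho=\varrho/2$ for admissible $v$.

\begin{lemma}\label{Lemma: Cone}
Fix finitely many admissible vectors $v$ and a bounded set of eigenvalues $E$. There exist $\varepsilon$, a norm on $\C^N$, a decomposition $\C^N=X^-\oplus X^+$ with $\dim X^-=N_S$, and numbers $\gamma_-<\gamma_+$ with $\gamma_-<0$, such that the components of $u\neq0$ satisfy
\[
\partial_v|u^-|\leq\gamma_-\varrho\,|u^-|\ \text{ if }|u^+|\leq|u^-|,\qquad
\partial_v|u^+|\geq\gamma_+\varrho\,|u^+|\ \text{ if }|u^+|\geq|u^-|
\]
wherever $y\in\cU(\bar y,\varepsilon)$. If $\bar y=e_i$, one can take $\gamma_+>0$.
\end{lemma}

\begin{proof}
Let $X^-$ be the distinguished eigenspace in Lemma \ref{Lemma: Perron}, and $X^+$ the sum of the others. The nilpotent parts of the $C^0(v,\bar y)$ commute. They can therefore be made simultaneously triangular and as small as we like, by choosing a suitable eigenbasis of the semisimple part. Declare this basis orthonormal. The inequalities follow from \eqref{Equation: Rescaled} once $\varepsilon$ is small.
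\end{proof}

Call a subspace $D\subseteq\cE(E,c)$ \textit{recessive} along a ray if $|u_\psi|/|u_{\psi'}|\to0$ along it for all $\psi\in D$ and $\psi'\notin D$. Any two recessive subspaces along a ray are nested, so there is at most one of each dimension.

Consider a ray on which Lemma \ref{Lemma: Cone} applies. A solution that leaves the cone $|u^+|\leq|u^-|$ never returns, and $|u|$ is then eventually bounded below by a positive multiple of $e^{2\gamma_+\varrho}$. A solution that stays in the cone is $O(e^{2\gamma_-\varrho})$. The solutions that stay therefore form a recessive subspace, which projects injectively to $X^-$. It contains every limit of the $N_S$-dimensional subspaces $\{\psi:u^+(x_n)=0\}$, as $x_n$ tends to infinity along the ray. We conclude that
\begin{equation}\label{Equation: Recessive}
\textit{the solutions staying in the cone form the recessive subspace of dimension }N_S.
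\end{equation}
The ratios $|u_\psi|/|u_{\psi'}|$ for this subspace are $O(e^{-2(\gamma_+-\gamma_-)\varrho})$. By \eqref{Equation: Gronwall}, it remains recessive along all sufficiently small translates of the ray.

\subsection{Decay across a wall}\label{Subsection: Walls}
Suppose that $c_i>0$, the other $c_j$ being arbitrary. Along the ray $tv_i$, $t\to+\infty$, the point $y$ eventually lies in $\cU(e_i,\varepsilon)$. Let $D_i\subseteq\cE(E,c)$ be the recessive subspace of dimension $N/2$ along this ray. For $\psi\in D_i$ the vector $\vec\psi(tv_i)$ is $O(\exp(-\gamma e^{t/2}))$ for some $\gamma>0$, locally uniformly in $\vec\psi(0)$ and the parameters. For $\psi\notin D_i$ it is unbounded.

\begin{proposition}\label{Proposition: Walls}
The subspace $D_i$ has the following properties.
\begin{itemize}
\item[(i)] It depends holomorphically on $E$ and on the $c_j$ with $j\neq i$.
\item[(ii)] It is unchanged if the ray is translated by any $x\in\ft$ with $\langle\alpha_i,x\rangle\in\R$.
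\item[(iii)] We have $\cE(E,c)=D_i\oplus T^{\omega_i}D_i$.
\end{itemize}
\end{proposition}

\begin{proof}
Fix a large $t_0$ and identify solutions with their values $u(t_0v_i)$. For $t>t_0$, the subspace $\{u^+(tv_i)=0\}$ is the graph of a map $X^-\to X^+$ of norm at most $1$. This map is holomorphic in the parameters, and the graphs converge to $D_i$. Montel's theorem gives (i).

The translates in (ii) form a connected family of rays, to each of which \eqref{Equation: Recessive} eventually applies. The recessive subspace is locally constant in this family, and (ii) follows.

For (iii), suppose that $\psi$ and $T^{\omega_i}\psi$ both lie in $D_i$. Since $\langle\alpha_i,v_i-\omega_i\rangle=0$, part (ii) shows that $\vec\psi(tv_i)$ decays on both lines $\mathrm{Im}\,t=0$ and $\mathrm{Im}\,t=2\pi$. Regard a component of this vector as a function $g(z)$ of $z=e^{t/2}$, on the domain $\{\mathrm{Im}\,z\geq0,\ |z|\geq1\}$. It decays exponentially on both real rays, and $|g|\leq Ce^{C|z|}$ by \eqref{Equation: Gronwall}. The Phragm\'en--Lindel\"of principle in each quadrant shows that $e^{\ii Cz}g$ is bounded. In the variable $z+1/z$, this is a bounded holomorphic function on the upper half-plane that decays exponentially along the boundary. Its logarithmic integral diverges, so it vanishes. Hence $\psi=0$, and (iii) follows by counting dimensions.
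\end{proof}

This defines holomorphic subbundles $D_1,\ldots,D_r$ of $\cE(E,\tau)$ over $\C^r\times\C$. We define $D_0$ in the same way after moving the origin to $-\tau v_0$, which makes $c_0=1$. For real $\tau$ this move has no effect, by (ii).

\subsection{Square-integrability}\label{Subsection: L2}
We must also control the directions in which several $y_i$ are large.

\begin{proposition}\label{Proposition: L2}
Let $\tau\in\R$ and $E\in\C^r$.
\begin{itemize}
\item[(i)] Every square-integrable element of $\cE(E,\tau)$ lies in $\bigcap_{i\in I}D_i$.
\item[(ii)] For each $S$ there is a subspace $D_S\subseteq\bigcap_{i\in S}D_i$ of dimension $N_S$, and every element of $\bigcap_SD_S$ is square-integrable.
\end{itemize}
\end{proposition}

\begin{proof}
Part (i) holds because an $L^2$ eigenfunction has bounded derivatives.

Along a ray $x+tv_S$ with $x\in\fa$, the point $y/\varrho^2$ tends to an element of $Y$ with support $S$. By \eqref{Equation: Recessive}, there is a recessive subspace of dimension $N_S$. It is locally constant in $x$, hence independent of $x$, and we call it $D_S$.

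Fix $i\in S$ and apply Lemma \ref{Lemma: Cone} to $\bar y=e_i$ and the two admissible vectors $v_i,v_S$. Choose $x\in\fa$ with $y(x)\in\cU(e_i,\varepsilon)$. In both directions $y_i$ increases and no ratio $y_j/y_i$ increases. The lemma therefore applies on the whole quadrant $x+\R_{\geq0}v_i+\R_{\geq0}v_S$. Let $D$ be a limit of the subspaces $\{u^+(x+nv_i+nv_S)=0\}$ as $n\to\infty$. Solutions cannot enter the cone in either direction, so the elements of $D$ lie in the cone on both edges of the quadrant. Thus $D$ is the recessive subspace of dimension $N/2$ along both edges. One edge gives $D=D_i$, and the other gives $D_S\subseteq D$.

Now let $\psi\in\bigcap_SD_S$. Apply Lemma \ref{Lemma: Cone} to each $\bar y\in Y$ with the vector $v_S$, where $S$ is the support of $\bar y$. Cover $Y$ by finitely many of the resulting neighbourhoods, shrunk to half their size. As $x\to\infty$ in $\fa$, we have $\varrho\to\infty$, and $y/\varrho^2$ approaches $Y$ because $y^m=q$. Hence there is an $\eta>0$ with the following property: for every $x$ outside a compact set, some ray $x+tv_S$, $t\geq-\eta$, lies in one of the finitely many corresponding sets $\cU(\bar y,\varepsilon)$. Since $\psi\in D_S$, it stays in the cone along this ray. We obtain
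\[
|u(x)|\leq Ce^{-\gamma\varrho(x)}|u(x-\eta v_S)|,\qquad\varrho(x-\eta v_S)=e^{-\eta/2}\varrho(x),
\]
with $C,\gamma>0$ independent of $x$. The factor $Ce^{-\gamma\varrho}$ is less than $1$ outside a compact set, so iteration shows that $u$ is bounded. One more application gives $\psi=O(e^{-\gamma\varrho})$. As $\varrho$ grows exponentially in $|x|$, we conclude that $\psi\in L^2(\fa)$.
\end{proof}

\section{The Nekrasov--Shatashvili function}\label{Section: NS}
Section \ref{Subsection: Floquet} justifies the definitions \eqref{Equation: Limits}--\eqref{Equation: W}. Section \ref{Subsection: Reflection} then expresses each $D_i$ in terms of the functions $\chi_a$ (Proposition \ref{Proposition: Reflection}).

\subsection{Floquet solutions}\label{Subsection: Floquet}
On series in $y$ we have $\nabla y^n=\bar n\,y^n$ and $q\partial_q=y_0\partial_{y_0}$. Equation \eqref{Equation: Nonstationary} therefore reads
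\begin{equation}\label{Equation: Recursion}
(\mathsf Q-V)Z=0,\qquad\mathsf Qy^n:=Q(n)y^n,\qquad Q(n):=|\bar n|^2+2\langle a,\bar n\rangle+2\kappa n_0.
\end{equation}
The polynomial $Q(n)$ is non-zero for $n\in\N^I\setminus\{0\}$, so $Z$ exists and is unique. Let $\mathcal O$ be the ring of rational functions of $(a,\kappa)$ having no pole along the divisor $\kappa=0$.

\begin{proposition}\label{Proposition: Floquet}
The limits \eqref{Equation: Limits} exist, and $e^{-\Wi/\kappa}Z$ has coefficients in $\mathcal O$. There is a $\delta>0$ such that the following hold with $q_1:=\delta^h$.
\begin{itemize}
\item[(i)] The series $\log F$ and $\Wi$ converge to bounded holomorphic functions for $a\in\cT$, $|y_j|<\delta$ and $|q|<q_1$.
\item[(ii)] The function $e^{\langle a,x\rangle}F$ is a joint eigenfunction. Its eigenvalue $E(a,q)$ is holomorphic, and satisfies \eqref{Equation: Matone} and $E_k(a,0)=f_k(a)$.
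\item[(iii)] The function $\Wi$ is real for $a\in\ii\fa$ and real $q$.
\end{itemize}
\end{proposition}

\begin{proof}
Write $\log Z=f+U/\kappa$, where $f$ contains only monomials with $\bar n\neq0$ and $U$ is a series in $q$. Then \eqref{Equation: Recursion} becomes
\begin{equation}\label{Equation: Riccati}
\mathsf Qf+2q\partial_qU=V-\langle\nabla f,\nabla f\rangle.
\end{equation}
Solving this recursively never requires division by $\kappa$. So $f$ and $U$ have coefficients in $\mathcal O$. This proves the first assertion, with $\Wi=U|_{\kappa=0}$ and $\log F=(f+\partial_\kappa U)|_{\kappa=0}$.

Now set $\kappa=0$, and use the Banach algebra norm $\|\sum g_ny^n\|:=\sum\sup_{\cT}|g_n|\,\delta^{\sum_jn_j}$. Let $G$ send $y^n$ to $\bar n\,y^n/Q(n)$ if $\bar n\neq0$, and to zero otherwise. By \eqref{Equation: Denominators}, its norm is bounded independently of $\delta$. The series $g:=\nabla f$ satisfies $g=G(V-\langle g,g\rangle)$, and $\|V\|=O(\delta)$. The contraction principle gives $\|g\|=O(\delta)$ for small $\delta$. Differentiating \eqref{Equation: Riccati} in $\kappa$ shows that $g':=\nabla\partial_\kappa f$ satisfies
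\[
g'=-2G\big(\langle g,g'\rangle+y_0\partial_{y_0}f\big).
\]
After decreasing $\delta$, the last term has finite norm, and so does $g'$. The series $f$ and $\partial_\kappa f$ are recovered boundedly from their gradients. The series $U$ and $\partial_\kappa U$ are recovered from the terms of \eqref{Equation: Riccati} with $\bar n=0$. This proves (i).

Put $\phi_a:=e^{\langle a,x\rangle}F$. Equation \eqref{Equation: Riccati} says that $H_1\phi_a=E_1\phi_a$, with $E_1$ as in \eqref{Equation: Matone}. Since $H_k$ commutes with $H_1$ and with $q$, the convergent series $E_k:=(H_k\phi_a)/\phi_a$ is killed by $\Delta+2\langle a+\nabla f,\nabla\rangle$. A monomial of least degree with $\bar n\neq0$ could not cancel in this equation. Hence $E_k$ is a series in $q$, and its constant term is $f_k(a)$. This proves (ii).

Finally, $\phi_{-a}H_1\phi_a-\phi_aH_1\phi_{-a}$ is a divergence, so it has no monomials with $\bar n=0$. It follows that $E_1(-a,q)=E_1(a,q)$. Thus $\Wi$ is even in $a$. Its coefficients are real rational functions, which gives (iii).
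\end{proof}

If $|e^\tau|<q_1$, the inequalities $|y_j(x)|<\delta$ define a non-empty convex tube in $\ft$. The function $\chi_a$ therefore extends to a non-zero element of $\cE(E(a,e^\tau),\tau)$, and
\begin{equation}\label{Equation: Monodromy}
T^\lambda\chi_a=e^{2\pi\ii\langle a,\lambda\rangle}\chi_a.
\end{equation}

\subsection{Reflection at a wall}\label{Subsection: Reflection}
The next lemma extends the classical expansion of Mathieu functions in Bessel functions. We prove it before letting $\kappa$ tend to zero, because the affine reflection shifts $a$ by a multiple of $\kappa$. This shift is what produces the derivative of $\Wi$. Set $\beta_0:=\exp(-\partial_\theta\Wi(a,q))$, the derivative being taken in $a$, and $\beta_i:=1$ for $i\geq1$.

\begin{lemma}\label{Lemma: Bessel}
The functions $\Wi$ and $E$ are $W$-invariant in $a$. Let $a\in\cT$ be regular, let $i\in I$, and put $\nu:=\langle a,\alpha_i^\vee\rangle$. Expand
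\begin{equation}\label{Equation: Combination}
\Xi:=\frac{F(a;y)}{\Gamma(1+\nu)}-\beta_i\,\frac{y_i^{-\nu}F(s_ia;y)}{\Gamma(1-\nu)}
\end{equation}
in the variables $y_j$, $j\neq i$. Then each coefficient is a finite linear combination of powers of $y_i$ times Macdonald functions $K_{\nu+l}(2\sqrt{y_i})$, $l\in\Z$.
\end{lemma}

\begin{proof}
Treat $(a,\kappa)$ as indeterminates at first, and put $\nu:=\langle a,\alpha_i^\vee\rangle+\delta_{i0}\kappa$. For $j\neq i$, set $k_{ij}:=-\langle\alpha_j,\alpha_i^\vee\rangle\in\N$ and $z_j:=y_jy_i^{k_{ij}/2}$. A monomial $z^k=y^{n(k)}$ has $\overline{n(k)}$ orthogonal to $\alpha_i$, so that
\[
Q(n(k)+te_i)=Q(n(k))+|\alpha_i|^2\,t(t+\nu).
\]
Consider the two families $\mathsf I_l^\pm:=y_i^{-\nu/2}I_{\pm(\nu+l)}(2\sqrt{y_i})$, $l\in\Z$. Bessel's equation and recurrence give, for either sign,
\[
(\mathsf Q-|\alpha_i|^2y_i)\,z^k\mathsf I_l^\pm=Q\big(n(k)+\tfrac l2e_i\big)\,z^k\mathsf I_l^\pm,\qquad
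y_i^{-1/2}\mathsf I_l^\pm=\frac{\mathsf I_{l-1}^\pm-\mathsf I_{l+1}^\pm}{\nu+l}.
\]
The remaining terms of $V$ are multiples of $z_j(y_i^{-1/2})^{k_{ij}}$. We can therefore solve \eqref{Equation: Recursion} recursively in $k$ by series
\[
\Sigma^\pm=\sum_{k,l}\sigma_{k,l}\,z^k\mathsf I_l^\pm,\qquad\sigma_{0,0}=1,
\]
with the \textit{same} rational coefficients for both signs. Here $|l|\leq\sum_jk_jk_{ij}$, and $l$ has the same parity as this bound. Thus $n(k)\pm\frac l2e_i\in\N^I$, and the denominators in the recursion are non-zero.

It follows that $\Gamma(1+\nu)\Sigma^+$ and $\Gamma(1-\nu)y_i^\nu\Sigma^-$ are power series with constant term $1$. Moreover, $Q(n-\nu e_i)$ is the result of replacing $a$ by $a':=a-\nu\alpha_i$ in $Q(n)$. Uniqueness in \eqref{Equation: Recursion} yields
\[
\Sigma^+=\frac{Z(a,\kappa;y)}{\Gamma(1+\nu)},\qquad\Sigma^-=\frac{y_i^{-\nu}Z(a',\kappa;y)}{\Gamma(1-\nu)}.
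\]

Multiply both series by $e^{-\Wi(a,q)/\kappa}$. Since $q$ is a monomial in the $z_j$, the products again have Bessel expansions with common coefficients $\sigma'_{k,l}$. For fixed $k$, the series $\Gamma(1+\nu)\mathsf I_l^+$ have coefficients in $\mathcal O$, distinct leading exponents, and leading coefficients that are units. Proposition \ref{Proposition: Floquet} therefore gives $\sigma'_{k,l}\in\mathcal O$. The same triangularity shows that $\sigma'_{k,l}|_{\kappa=0}$ is finite at all regular $a\in\cT$.

Consequently $e^{-\Wi(a,q)/\kappa}Z(a',\kappa;y)$ has coefficients in $\mathcal O$. So does $e^{-\Wi(a',q)/\kappa}Z(a',\kappa;y)$. Taking logarithms, the same is true of
\begin{equation}\label{Equation: Difference quotient}
\big(\Wi(a',q)-\Wi(a,q)\big)/\kappa.
\end{equation}
Hence $\Wi(s_ia,q)=\Wi(a,q)$. For $i\geq1$ the quotient \eqref{Equation: Difference quotient} is then zero. For $i=0$ we have $a'=s_0(a-\kappa\theta)$, so it tends to $-\partial_\theta\Wi(a,q)$. Setting $\kappa=0$, we find that
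\[
\Xi=\sum_{k,l}\sigma'_{k,l}\,z^k(\mathsf I_l^+-\mathsf I_l^-).
\]
Since $I_\mu-I_{-\mu}$ is a multiple of $K_\mu$, this proves the last assertion.

It remains to see that $E$ is invariant. Apply $H_k-E_k(a,q)$ to $e^{\langle a,x\rangle}\Xi$ and remove the exponential factor. The coefficients of the result still decay as $y_i\to+\infty$. The result is also $E_k(s_ia,q)-E_k(a,q)$ times the second term of \eqref{Equation: Combination}. If this difference were non-zero, the lowest coefficient would be a non-zero multiple of a power of $y_i$ times $I_{-\nu}(2\sqrt{y_i})$, which grows. So the difference vanishes for regular $a$, and hence for all $a$.
\end{proof}

Call $(E,\tau)$ \textit{perturbative} if $|e^\tau|<q_1$ and $E=E(a,e^\tau)$ for some regular $a\in\cT$. By Lemma \ref{Lemma: Bessel} and \eqref{Equation: Monodromy}, the functions $\chi_{a'}$, $a'\in Wa$, are then a basis of $\cE(E,\tau)$. The function $\cW$ is $W$-invariant, since the integrals in \eqref{Equation: W} are even in their upper limits.

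\begin{proposition}\label{Proposition: Reflection}
At a perturbative point, $D_i$ is spanned by the following vectors, with $a'\in Wa$:
\[
\chi_{a'}-\chi_{s_ia'}\quad\text{if }i\geq1,\qquad\qquad\chi_{a'}-e^{-\partial_\theta\cW(a',\tau)}\chi_{s_0a'}\quad\text{if }i=0.
\]
\end{proposition}

\begin{proof}
These vectors span at least $N/2$ dimensions. It thus suffices to show that they lie in $D_i$, and we may take $a'=a$.

We first pass from coefficientwise decay to actual decay. Fix $c_i\in(0,\delta)$, and let $c':=(c_j)_{j\neq i}$ vary in the polydisc of radius $\delta$. Then $\psi:=e^{\langle a,x\rangle}\Xi$ is a holomorphic family of elements of $\cE(E(a,c^m),c)$. By Lemma \ref{Lemma: Bessel}, each Taylor coefficient of $\vec\psi(tv_i)$ at $c'=0$ tends to zero as $t\to+\infty$.

Identify solutions with their values $\vec\psi(0)$, and choose a complement $X$ to $D_i$ at $c'=0$. By Proposition \ref{Proposition: Walls}(i), near $c'=0$ there is a holomorphic decomposition $\psi=\psi'+\psi''$ with $\psi'\in D_i$ and $\psi''\in X$. The decay of $\psi'$ is uniform in $c'$, so its Taylor coefficients decay by Cauchy's estimates. Hence those of $\psi''$ decay as well. If $\psi''\neq0$, then a non-zero Taylor coefficient of least degree solves the system at $c'=0$, lies in $X$, and decays. This is impossible. So $\psi\in D_i$ near $c'=0$, and therefore on the whole polydisc.

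For $|e^\tau|<q_1$, there is a point of $\ft$ at which all $|y_j|<\delta$ and $\langle\alpha_i,x\rangle+\delta_{i0}\tau$ is real. Taking it as origin, we conclude that $e^{\langle a,x\rangle}\Xi\in D_i\subseteq\cE(E,\tau)$.

We finish by matching constants. For $i\geq1$, the reflection $s_i$ permutes $\cR_+\setminus\{\alpha_i\}$. Hence $e^{\langle a,x\rangle}\Xi$ is a non-zero multiple of $\chi_a-\chi_{s_ia}$. For $i=0$, the positive roots made negative by $s_0$ are those with $\langle\alpha,\theta\rangle>0$. Write $\Gamma_\alpha:=\Gamma(1-\langle a,\alpha^\vee\rangle)/\Gamma(1+\langle a,\alpha^\vee\rangle)$. Then $e^{\langle a,x\rangle}\Xi$ is a non-zero multiple of
\[
\chi_a-\Big(e^{\tau\langle a,\theta\rangle}\,\beta_0\,\Gamma_\theta\prod_{\alpha\in\cR_+,\ \langle\alpha,\theta\rangle>0}\Gamma_\alpha\Big)\chi_{s_0a}.
\]
The number $c_\alpha\langle\alpha^\vee,\theta\rangle$ is the smaller of the Cartan integers $\langle\alpha,\theta^\vee\rangle$ and $\langle\theta,\alpha^\vee\rangle$. It equals $2$ for $\alpha=\theta$, and $1$ for the other roots in the product. By \eqref{Equation: W}, the expression in parentheses is $e^{-\partial_\theta\cW(a,\tau)}$.
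\end{proof}

\section{The relationship between the spectrum and $\cZ$}\label{Section: Relationship}
Section \ref{Subsection: Action} constructs the action of $\widetilde W$ on every eigenspace. The two main theorems are then proved in \ref{Subsection: Proof 1} and \ref{Subsection: Proof 2}.

\subsection{An action of the affine Weyl group}\label{Subsection: Action}
Since $E_k(a,0)=f_k(a)$, the map $(a,\tau)\mapsto(E(a,e^\tau),\tau)$ is somewhere a local biholomorphism. The perturbative points therefore contain a non-empty open subset of $\C^r\times\C$. An identity between holomorphic endomorphisms of $\cE$, or an upper bound for the rank of one, thus holds everywhere once it holds at perturbative points. We refer to this as \textit{continuation}.

At a perturbative point, define an action of $\widetilde W$ on $\cE(E,\tau)$ by
\begin{equation}\label{Equation: Action}
w\chi_{a'}:=\sgn(w)\chi_{wa'},\qquad\mathsf b^\mu\chi_{a'}:=e^{\partial_\mu\cW(a',\tau)}\chi_{a'},\qquad a'\in Wa.
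\end{equation}
This is an action because $\cW$ is invariant. By \eqref{Equation: Monodromy}, it satisfies
\begin{equation}\label{Equation: Cross relations}
wT^\lambda=T^{w\lambda}w,\qquad\mathsf b^\mu T^\lambda=T^\lambda\mathsf b^\mu.
\end{equation}
Proposition \ref{Proposition: Reflection} says precisely that $D_i$ is the fixed space of $\tilde s_i$.

At an arbitrary point, let $P_i$ be the projection onto $T^{\omega_i}D_i$ with kernel $D_i$. By Proposition \ref{Proposition: Walls}, it is holomorphic on all of $\C^r\times\C$.

\begin{proposition}\label{Proposition: Action}
The action \eqref{Equation: Action} extends to a holomorphic action of $\widetilde W$ on $\cE$ over $\C^r\times\C$, satisfying \eqref{Equation: Cross relations} and
\begin{equation}\label{Equation: Reflection operator}
1-\tilde s_i=(1-T^{-\alpha_i^\vee})P_i,\qquad i\in I.
\end{equation}
The following hold at every point $(E,\tau)$.
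\begin{itemize}
\item[(i)] For every $S$, we have $\dim\bigcap_{i\in S}D_i\leq N_S$.
\item[(ii)] The algebra $R^W$ acts through a point $s\in A/W$, which is holomorphic in $(E,\tau)$.
\item[(iii)] The intersection $D_1\cap\cdots\cap D_r$ is a line, varying holomorphically. If $\Phi$ spans it, then $\Phi$ is fixed by $W$, and $f\mapsto f\Phi$ is an isomorphism $R_s\to\cE(E,\tau)$.
\end{itemize}
\end{proposition}

\begin{proof}
At a perturbative point, both sides of \eqref{Equation: Reflection operator} vanish on $D_i$. For $\psi\in D_i$, both send $T^{\omega_i}\psi$ to $(T^{\omega_i}-T^{\omega_i-\alpha_i^\vee})\psi$. So \eqref{Equation: Reflection operator} holds there, and we use it to define $\tilde s_i$ everywhere. The relations of $\widetilde W$, the relations \eqref{Equation: Cross relations}, and (ii) all follow by continuation.

Put $\tilde\pi_i:=\tilde s_i+P_i$, and form the products $\tilde\pi_S$ as in \eqref{Equation: pi}. These are holomorphic everywhere, and $\tilde\pi_S$ is the identity on $\bigcap_{i\in S}D_i$. At a perturbative point the operators $1-T^{\alpha^\vee}$ are invertible. The algebra $R'\rtimes W_S$ then acts with $s_i\mapsto\tilde s_i$, and $\pi_i$ acts as $\tilde\pi_i$. By \eqref{Equation: Demazure}, the image of $\tilde\pi_S$ consists of vectors fixed by all $\tilde s_i$, $i\in S$. The fixed space has dimension $N_S$, because $W_S$ permutes the lines $\C\chi_{a'}$ freely. By continuation, at every point $\tilde\pi_S$ has rank at most $N_S$ and $P_i\tilde\pi_S=0$ for $i\in S$. Hence the image of $\tilde\pi_S$ is $\bigcap_{i\in S}D_i$, and (i) follows.

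Now take $S=\{1,\ldots,r\}$, so that $N_S=1$. The identity \eqref{Equation: Dual bases} holds on $\cE$ by continuation. The image of $\tilde\pi_S$ therefore generates $\cE(E,\tau)$ over $R$. In particular $\tilde\pi_S$ has constant rank one, and its image is a line subbundle. A spanning vector is $W$-fixed by \eqref{Equation: Reflection operator}. The map $R_s\to\cE(E,\tau)$ is a surjection between spaces of dimension $N$, which proves (iii).
\end{proof}

\subsection{Proof of Theorem \ref{Theorem: Main}}\label{Subsection: Proof 1}
Let $s$ and $\Phi$ be as in Proposition \ref{Proposition: Action}. Each $\mathsf b^\mu$ commutes with $R$, so it acts as multiplication by a unique $b^\mu\in R_s^\times$. These elements depend holomorphically on $(E,\tau)$, and they satisfy \eqref{Equation: Z1} by \eqref{Equation: Cross relations}.

If $\mu\in M\cap\R\alpha$, then $\mathsf b^\mu s_\alpha$ is a reflection in $\widetilde W$, and hence conjugate to some $\tilde s_i$. By \eqref{Equation: Reflection operator}, the image of $1-\mathsf b^\mu s_\alpha$ lies in $(1-T^{\alpha^\vee})\cE(E,\tau)$. Applying this operator to $\Phi$ gives \eqref{Equation: Z2}. We obtain a holomorphic map
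\[
\varphi:\C^r\times\C\to\cZ,\qquad(E,\tau)\mapsto\big(s,(b^\mu)_{\mu\in M}\big).
\]
It satisfies \eqref{Equation: Main} by \eqref{Equation: Monodromy} and \eqref{Equation: Action}. It is unique because the perturbative points contain an open set.

\begin{lemma}\label{Lemma: Identity section}
We have $\Phi\in D_0$ if and only if $\varphi(E,\tau)$ lies on the identity section.
\end{lemma}

\begin{proof}
Put $b:=b^\theta$. Since $W\theta$ spans $M$, the identity section is defined by $b=1$. As $\tilde s_0\Phi=b\Phi$, equation \eqref{Equation: Reflection operator} gives
\begin{equation}\label{Equation: b}
(1-b)\Phi=(1-T^\theta)P_0\Phi.
\end{equation}
If $\Phi\in D_0$, then $b=1$ follows at once.

The converse needs more care, because $1-T^\theta$ may be a zero divisor in $R_s$. Consider the divided difference $\mathsf d(f):=(f-s_0f)/(1-T^\theta)$ on $R$. It is $R^W$-linear, so it acts on each $R_s$. We have $s_0b=b^{-1}$, and therefore
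\[
(1+b^{-1})(1-b)=b^{-1}-b=-(1-T^\theta)\,\mathsf d(b).
\]
Multiply \eqref{Equation: b} by $1+b^{-1}$. At perturbative points we may cancel $1-T^\theta$, obtaining
\[
(1+b^{-1})P_0\Phi=-\mathsf d(b)\Phi.
\]
By continuation this holds everywhere. If $b=1$, it says that $2P_0\Phi=0$, i.e.\ $\Phi\in D_0$.
\end{proof}

Now let $\tau$ be real. Propositions \ref{Proposition: L2}(ii) and \ref{Proposition: Action}(i) force $D_S=\bigcap_{i\in S}D_i$ for every $S$. Proposition \ref{Proposition: L2} then gives
\begin{equation}\label{Equation: Bound states}
\cE(E,\tau)\cap L^2(\fa)=\bigcap_{i\in I}D_i=\C\Phi\cap D_0.
\end{equation}
This space has dimension at most one. By Lemma \ref{Lemma: Identity section}, it is non-zero exactly when $\varphi(E,\tau)$ lies on the identity section. Theorem \ref{Theorem: Main} is proved. \qed

\subsection{Proof of Theorem \ref{Theorem: Bethe}}\label{Subsection: Proof 2}
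Write $\ell:=-\tau$, and let $M^*_{++}$ be the set of strictly dominant elements of $M^*$. By Proposition \ref{Proposition: Floquet}(iii), the following is a real $W$-invariant function of $k\in\fa$:
\[
\mathcal Y(k):=-\cW(\ii k,\tau)=\frac\ell2|k|^2+2\sum_{\alpha\in\cR_+}c_\alpha\int_0^{\langle k,\alpha^\vee\rangle}\arg\Gamma(1+\ii z)\,dz-\Wi(\ii k,q).
\]
The derivative of $\arg\Gamma(1+\ii z)$ is $\mathrm{Re}(\Gamma'/\Gamma)(1+\ii z)$, which is at least $\Gamma'(1)$ for real $z$. The function $\Wi$ is $O(q)$ uniformly on $\cT$, so its derivatives are $O(q)$ uniformly on $\ii\fa$. The Hessian of $\mathcal Y$ is therefore at least $\ell-C$ everywhere, for a constant $C$. Choose $q_0<q_1$ so that $\ell>C+1$ for $q<q_0$.

For such $q$, the map $\nabla\mathcal Y$ is a $W$-equivariant analytic diffeomorphism of $\fa$. The Bethe equation for $a=\ii k$ reads $\nabla\mathcal Y(k)=2\pi\xi$. This proves (i). The solution $a_\xi=\ii k_\xi$ is regular and analytic in $q$, and different $\xi\in M^*_{++}$ give different $W$-orbits.

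By Proposition \ref{Proposition: Reflection} and \eqref{Equation: Bound states}, the function $\Phi_\xi:=\sum_w\sgn(w)\chi_{wa_\xi}$ is a non-zero element of $L^2(\fa)$. Its joint eigenvalue determines the orbit of $e^{2\pi\ii a_\xi}$, by \eqref{Equation: Main}, and hence determines $\xi$. So the $\Phi_\xi$ are mutually orthogonal. We have $k_\xi=O(1/\ell)$ and thus $\ell k_\xi\to2\pi\xi$ as $\ell\to\infty$. By \eqref{Equation: Matone}, the energies $\lambda_\xi:=-E_1(a_\xi,q)$ satisfy
\begin{equation}\label{Equation: Limit}
\ell^2\lambda_\xi\to4\pi^2|\xi|^2.
\end{equation}
Completeness will follow from two lemmas.

\begin{lemma}\label{Lemma: Low energies}
Fix $\Omega>0$. For all sufficiently large $\ell$, every eigenspace of $-\Delta+V$ with eigenvalue at most $\Omega/\ell^2$ is spanned by functions $\Phi_\xi$.
\end{lemma}

\begin{proof}
Increase $\Omega$ so that it differs from every $4\pi^2|\xi|^2$. Let $d$ be the number of $\xi\in M^*_{++}$ with $4\pi^2|\xi|^2<\Omega$. In view of \eqref{Equation: Limit}, it suffices to show that there are at most $d$ eigenvalues in the stated range.

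Substitute $x=-\ell x'$. The operator $\ell^2(-\Delta+V)$ becomes $-\Delta_{x'}+\ell^2V$. Outside the alcove
\[
\mathsf A:=\{x'\in\fa:\ \langle\alpha_i,x'\rangle>0\text{ for }i\geq1,\ \langle\theta,x'\rangle<1\},
\]
some $y_i$ is at least $1$, so $\ell^2V$ tends to infinity uniformly there. Suppose that there are $d+1$ orthonormal eigenfunctions in our range along a sequence $\ell\to\infty$. Rescale them unitarily. By Rellich's theorem, a subsequence converges to $d+1$ orthonormal functions in $H_0^1(\mathsf A)$, on whose span the Rayleigh quotient is at most $\Omega$.

On the other hand, odd reflection under $\widetilde W$ shows that the Dirichlet eigenfunctions of $\mathsf A$ are the sums $\sum_w\sgn(w)e^{2\pi\ii\langle w\xi,x'\rangle}$, $\xi\in M^*_{++}$. Only $d$ of these have eigenvalue at most $\Omega$. This contradicts the min-max principle.
\end{proof}

The operators $-\Delta+V$, $q>0$, have compact resolvent and a common form domain, and their forms are affine in $q$. By \cite[Chapter VII]{Kato}, their eigenvalues can be listed with multiplicity by a sequence of real-analytic functions on $(0,\infty)$, with analytic normalized eigenfunctions. We call these functions \textit{branches}. Branches may cross, so the next bound requires an argument.

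\begin{lemma}\label{Lemma: Branches}
Every branch $\lambda$ is $O(\ell^{-2})$ as $\ell\to\infty$.
\end{lemma}

\begin{proof}
Let $\psi$ be the normalized eigenfunction, and write $\mathbb E[f]:=\int f|\psi|^2$. First-order perturbation theory gives $-d\lambda/d\ell=\mathbb E[|\alpha_0|^2y_0]=:\Pi>0$. In particular, $\lambda$ is bounded as $\ell\to\infty$. The identity $\mathbb E[\nabla V]=0$ implies that $\mathbb E[|\alpha_i|^2y_i]=m_i\Pi$ for all $i$, so $\mathbb E[V]=h\Pi$. The virial identity $2\int|\nabla\psi|^2=\mathbb E[\langle x,\nabla V\rangle]$ now becomes
\[
2\lambda=(\ell+2h)\Pi+\sum_{i\in I}|\alpha_i|^2\,\mathbb E[y_i\log y_i].
\]
Pairing the eigenvalue equation with $V\bar\psi$ gives
\[
\mathbb E[V^2]\leq\lambda\,\mathbb E[V]+\tfrac12\mathbb E[\Delta V]=O(\Pi).
\]
Since $y\log y\leq y^2$, we obtain $2\lambda\leq-(\ell+C)\,d\lambda/d\ell$ for large $\ell$ and some constant $C$. Hence $(\ell+C)^2\lambda$ is eventually non-increasing.
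\end{proof}

Consider the branches and the energies $\lambda_\xi$ as analytic functions on $(0,q_0)$. Outside a countable set of values of $q$, two of them take the same value only if they are identical. Evaluating at such a $q$ shows that each $\lambda_\xi$ is a branch.

Conversely, let $\lambda$ be a branch that occurs $d$ times in the list. Choose $q$ outside the countable set and so small that Lemmas \ref{Lemma: Low energies} and \ref{Lemma: Branches} apply to $\lambda(q)$. The corresponding eigenspace has dimension $d$ and is spanned by functions $\Phi_\xi$. Exactly $d$ of the $\lambda_\xi$ are therefore identically equal to $\lambda$.

The two lists thus agree with multiplicity, which is the last assertion of Theorem \ref{Theorem: Bethe}. It follows that for every $q<q_0$, each eigenspace of $-\Delta+V$ contains as many of the orthogonal functions $\Phi_\xi$ as its dimension. This proves (ii). \qed

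\begin{thebibliography}{99}

\bibitem{AFKRY} C. Ahn, V. A. Fateev, C. Kim, C. Rim and B. Yang, \textit{Reflection amplitudes of ADE Toda theories and thermodynamic Bethe ansatz}, Nuclear Phys. B 565 (2000), 611--628.

\bibitem{AT} L. F. Alday and Y. Tachikawa, \textit{Affine $SL(2)$ conformal blocks from 4d gauge theories}, Lett. Math. Phys. 94 (2010), 87--114.

\bibitem{An} D. An, \textit{Complete set of eigenfunctions of the quantum Toda chain}, Lett. Math. Phys. 87 (2009), 209--223.

\bibitem{BFM} R. Bezrukavnikov, M. Finkelberg and I. Mirkovi\'c, \textit{Equivariant homology and $K$-theory of affine Grassmannians and Toda lattices}, Compos. Math. 141 (2005), 746--768.

\bibitem{Braverman} A. Braverman, \textit{Instanton counting via affine Lie algebras I: equivariant $J$-functions of (affine) flag manifolds and Whittaker vectors}, CRM Proc. Lecture Notes 38 (2004), 113--132.

\bibitem{BE} A. Braverman and P. Etingof, \textit{Instanton counting via affine Lie algebras II: from Whittaker vectors to the Seiberg--Witten prepotential}, Progr. Math. 243 (2006), 61--78.

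\bibitem{CL} D. Cheong and C. Li, \textit{On the Conjecture $\mathcal O$ of GGI for $G/P$}, Adv. Math. 306 (2017), 704--721.

\bibitem{Crooks} P. Crooks, \textit{Kostant--Toda lattices and the universal centralizer}, J. Geom. Phys. 150 (2020), 103595.

\bibitem{Demazure} M. Demazure, \textit{D\'esingularisation des vari\'et\'es de Schubert g\'en\'eralis\'ees}, Ann. Sci. \'Ecole Norm. Sup. 7 (1974), 53--88.

\bibitem{DG} R. Donagi and D. Gaitsgory, \textit{The gerbe of Higgs bundles}, Transform. Groups 7 (2002), 109--153.

\bibitem{Etingof} P. Etingof, \textit{Whittaker functions on quantum groups and $q$-deformed Toda operators}, Amer. Math. Soc. Transl. Ser. 2, 194 (1999), 9--25.

\bibitem{FW} W. Fulton and C. Woodward, \textit{On the quantum product of Schubert classes}, J. Algebraic Geom. 13 (2004), 641--661.

\bibitem{GG} T. Gannon and V. Ginzburg, \textit{The coordinate ring of the universal centralizer via Demazure operators}, arXiv:2604.25842.

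\bibitem{GW1} R. Goodman and N. R. Wallach, \textit{Classical and quantum mechanical systems of Toda lattice type I}, Comm. Math. Phys. 83 (1982), 355--386.

\bibitem{GW3} R. Goodman and N. R. Wallach, \textit{Classical and quantum mechanical systems of Toda lattice type III}, Comm. Math. Phys. 105 (1986), 473--509.

\bibitem{Gutzwiller} M. C. Gutzwiller, \textit{The quantum mechanical Toda lattice I, II}, Ann. Physics 124 (1980), 347--381, and 133 (1981), 304--331.

\bibitem{JY} X. Jin and Z. Yun, \textit{Mirror symmetry of the affine Toda systems}, arXiv:2605.21159.

\bibitem{Kato} T. Kato, \textit{Perturbation theory for linear operators}, second edition, Springer, 1976.

\bibitem{KL} D. Kazhdan and G. Lusztig, \textit{Proof of the Deligne--Langlands conjecture for Hecke algebras}, Invent. Math. 87 (1987), 153--215.

\bibitem{KhL} S. Kharchev and D. Lebedev, \textit{Integral representation for the eigenfunctions of a quantum periodic Toda chain}, Lett. Math. Phys. 50 (1999), 53--77.

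\bibitem{Kim} B. Kim, \textit{Quantum cohomology of flag manifolds $G/B$ and quantum Toda lattices}, Ann. of Math. 149 (1999), 129--148.

\bibitem{Kostant} B. Kostant, \textit{The solution to a generalized Toda lattice and representation theory}, Adv. Math. 34 (1979), 195--338.

\bibitem{KK} B. Kostant and S. Kumar, \textit{$T$-equivariant $K$-theory of generalized flag varieties}, J. Differential Geom. 32 (1990), 549--603.

\bibitem{KT} K. K. Kozlowski and J. Teschner, \textit{TBA for the Toda chain}, in New trends in quantum integrable systems, World Scientific, 2011, 195--219.

\bibitem{Mare} A.-L. Mare, \textit{On the complete integrability of the periodic quantum Toda lattice}, Forum Math. 29 (2017), 1413--1428.

\bibitem{MY} C. Meneghelli and G. Yang, \textit{Mayer-cluster expansion of instanton partition functions and thermodynamic Bethe ansatz}, J. High Energy Phys. 05 (2014), 112.

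\bibitem{NRS} N. Nekrasov, A. Rosly and S. Shatashvili, \textit{Darboux coordinates, Yang--Yang functional, and gauge theory}, Nuclear Phys. B Proc. Suppl. 216 (2011), 69--93.

\bibitem{NS} N. Nekrasov and S. Shatashvili, \textit{Quantization of integrable systems and four dimensional gauge theories}, in XVIth International Congress on Mathematical Physics, World Scientific, 2010, 265--289.

\bibitem{NW} N. Nekrasov and E. Witten, \textit{The omega deformation, branes, integrability and Liouville theory}, J. High Energy Phys. 09 (2010), 092.

\bibitem{PG} V. Pasquier and M. Gaudin, \textit{The periodic Toda chain and a matrix generalization of the Bessel function recursion relations}, J. Phys. A 25 (1992), 5243--5252.

\bibitem{Sklyanin} E. K. Sklyanin, \textit{The quantum Toda chain}, Lecture Notes in Phys. 226 (1985), 196--233.

\bibitem{Steinberg} R. Steinberg, \textit{On a theorem of Pittie}, Topology 14 (1975), 173--177.

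\bibitem{Sutherland} B. Sutherland, \textit{A brief history of the quantum soliton with new results on the quantization of the Toda lattice}, Rocky Mountain J. Math. 8 (1978), 413--428.

\end{thebibliography}

\end{document}
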